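# Beilinson's conjecture for the symmetric square of an elliptic curve at s = 4, 6, 8

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weak form of Beilinson's conjecture for $L(\mathrm{Sym}^2E,n)$, for every elliptic curve $E/\mathbb Q$ and $n=4,6,8$, by constructing classes in $K_5$, $K_9$ and $K_{13}$ of $E\times E$. More generally, we treat the adjoint motive of every newform of weight 2. For all even $n\ge4$ we prove the same formula with extensions of Nori motives in place of $K$-theory. The classes come from the Siegel Eisenstein series of degree 2 and weight $n$, which we show to be motivic for $n\le8$.

## 1. Results

Let $f=\sum a_mq^m$ be a newform of weight 2 on $\Gamma_1(N)$, with character $\chi$ and coefficient field $K$. Necessarily $N\ge11$. Put $X=X_1(N)$ and $Y=Y_1(N)$.

Let $M_f$ be the summand of the Chow motive $h^1(X)$ attached to $f$, placed in degree 0. Let $\mathrm{Ad}_f$ be the trace-zero part of $M_f^\vee\otimes_KM_f$. Its $L$-function $L(\mathrm{Ad}f,s)$ takes values in $K\otimes\mathbb C$. If $f$ corresponds to an elliptic curve $E$, then
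$$\mathrm{Sym}^2h^1(E)=\mathrm{Ad}_f(-1),\qquad L(\mathrm{Sym}^2E,s)=L(\mathrm{Ad}f,s-1).$$

For $r\ge2$, the group $H^1_{\mathcal M}(\mathrm{Ad}_f(r))$ is a direct summand of $K_{2r-1}(X\times X)_{\mathbb Q}$. Beilinson's regulator maps it to
$$H^1_{\mathcal D}(\mathrm{Ad}_f(r))=(\mathrm{Ad}_{f,B}\otimes\mathbb R(r-1))^+.$$
This module has rank two over $K\otimes\mathbb R$ for even $r$. For odd $r$ it has rank one, with generator $(2\pi i)^{r-1}F_\infty$. Here $F_\infty$ is complex conjugation, viewed as a trace-zero endomorphism of the Betti realization $M_{f,B}$.

**Theorem 1.** Let $r\in\{3,5,7\}$. For every newform $f$ of weight 2, there is an integral class $\xi_f\in H^1_{\mathcal M}(\mathrm{Ad}_f(r))$ with
$$\operatorname{reg}(\xi_f)=(2\pi i)^{-2r}\,L(\mathrm{Ad}f,r)\,F_\infty. \tag{1}$$

This is the weak Beilinson conjecture with coefficients in $K$, as formulated in [Br, §1.3], at the point $s=r$. Indeed, $L(\mathrm{Ad}f,r)$ is invertible by the Euler product, so $\operatorname{reg}(\xi_f)$ generates $H^1_{\mathcal D}$. The conjecture predicts that the $L$-value is, up to $K^\times$, the determinant of
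$$0\to \mathrm{Ad}_{f,B}(r)^+\otimes\mathbb R\to \mathrm{Ad}_{f,dR}\otimes\mathbb R\to H^1_{\mathcal D}(\mathrm{Ad}_f(r))\to0 .$$
The motive $\bigwedge^3_K\mathrm{Ad}_f$ is trivial, via $\operatorname{tr}(x[y,z])$. The first term has rank two, so it contributes $(2\pi i)^{2r}$. By (1), the determinant is $L(\mathrm{Ad}f,r)$.

**Corollary 2.** Let $E/\mathbb Q$ be any elliptic curve and let $n\in\{4,6,8\}$. The weak Beilinson conjecture holds for $L(\mathrm{Sym}^2E,n)$. It also holds at $s=n$ for $h^2(E\times E)$ and for $h^2$ of the Kummer K3 surface of $E\times E$.

The first statement follows from Theorem 1 and modularity. The other two motives are sums of $\mathrm{Sym}^2h^1(E)$ and motives $h^0(\operatorname{Spec}k)(-1)$ of number fields $k$, to which Borel's theorem applies.

**Theorem 3.** For every newform $f$ of weight 2 and every odd $r\ge3$, there is an extension of $\mathbb Q(0)$ by $\mathrm{Ad}_f(r)$, in Nori's category of mixed motives over $\mathbb Q$, whose real Hodge class is the right side of (1).

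Thus the mixed-motive form of the weak conjecture holds at every rank-one point in the region of absolute convergence.

We do not prove that the regulator is injective, and we do not treat the rank-two points. For odd $r\ge9$, the $K$-theoretic statement is reduced to a single instance of the Beilinson–Hodge conjecture, which does not depend on $f$ (see §4).

### Previous results

Beilinson proved the weak conjecture for $L(f,n)$ for all $n\ge2$ [B2]. Brunault [Br] deduced an equivariant version for strongly modular abelian varieties. Deninger [De] treated Hecke characters of imaginary quadratic fields, which govern the CM case.

For products of two forms of weight 2, Beilinson [B1] treated the near-central point $s=2$, using $K_1(X\times X)$. The higher-weight versions [BC, KLZ] give no further point in weight 2. Applied to the symmetric square, these classes concern twists by odd characters [LZ]. The recent work [ABH] on squares of genus-two curves also concerns $K_1$ and the near-central point. For $L(\mathrm{Sym}^2E,3)$ there is numerical evidence [MS].

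To my knowledge, the conjecture was not known for $L(\mathrm{Sym}^2E,n)$ at any $n\ge3$, for any non-CM curve $E$.

### Method

The idea of obtaining mixed motives from Eisenstein cohomology is Harder's. Sangiovanni Vincentelli and Skinner [SS] construct an Euler system for the adjoint by pulling an Eisenstein class back along $\mathrm{SO}(2,2)\subset\mathrm{SO}(3,2)$ in relative cohomology; see the account in [HKM]. Our extensions are modelled on theirs. The $L$-function appears through a cohomological form of Garrett's pullback formula [Ga].

We add two ingredients.

* A lift of the Eisenstein class to $K$-theory in weights 4, 6 and 8 (§4). It uses results of Canning and Larson on Chow groups of moduli spaces of curves. Level one suffices for forms $f$ of every level (§5).
* An exact computation of the regulator. An explicit primitive of the Eisenstein form (§2) restricts to a sum of Thom forms of antiholomorphic Hecke correspondences (§6).

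### Conventions

Throughout, $r\ge3$ is odd and
$$n=r+1,\qquad j=n-3,\qquad d=2j+3.$$
Motives and Chow groups have rational coefficients, and $DM$ is Voevodsky's category. We use two standard facts on the regulator of a smooth complex variety $U$ [B1, EV].

**(R1)** The regulator of a class in $H^d_{\mathcal M}(U,\mathbb Q(d))$ is represented in analytic Deligne cohomology by a pair $(\Omega,\eta)$. Here $\Omega$ is the de Rham realization of the class, a logarithmic $d$-form. The form $\eta$ is smooth and $\mathbb R(d-1)$-valued, and $d\eta$ is the $\mathbb R(d-1)$-part of $\Omega$. It is determined up to exact forms.

**(R2)** If $m>\dim U$, then $H^i_{\mathcal D}(U,\mathbb R(m))=H^{i-1}(U,\mathbb R(m-1))$. This identification is compatible with the Betti realization of morphisms in $DM$. If $\dim U<d$, the class in (R1) is $[\eta]$.

## 2. A primitive of the Siegel Eisenstein form

Write elements of $\mathbb Q^4$ as rows $(a,b)=(a_1,a_2,b_1,b_2)$, with symplectic form $a\cdot b'-b\cdot a'$. The group $\mathrm{Sp}_4$ acts on the right on rows, and on the left on the Siegel space $\mathfrak H_2$. Write
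$$Z=\begin{pmatrix}\tau_1&u\\u&\tau_2\end{pmatrix},\qquad dZ=d\tau_1\wedge du\wedge d\tau_2 .$$

Let $V\subset\bigwedge^2\mathbb Q^4$ be the kernel of the symplectic contraction. A *Lagrangian bivector* is a generator of $\bigwedge^2\Pi$, where $\Pi$ is a Lagrangian plane. Let $v_0$ be the wedge of the last two basis vectors.

For a complex symmetric matrix $Z$, define a linear form on bivectors by
$$z_Z\big((a,b)\wedge(a',b')\big)=\det\begin{pmatrix}aZ+b\\a'Z+b'\end{pmatrix}.$$
For $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\mathrm{Sp}_4(\mathbb R)$ we have
$$z_Z(wg)=\det(CZ+D)\,z_{gZ}(w),\qquad z_Z(v_0g)=\det(CZ+D). \tag{2}$$

Let $\mathcal P_j$ be the space of homogeneous polynomials of degree $j$ on $V$. The group acts on $\mathcal P_j$-valued differential forms by $(\alpha|g)(w)=g^*(\alpha(wg^{-1}))$. Put
$$\Theta(w)=z_Z(w)^j\,dZ,\qquad \Theta_v=z_Z(v)^{-n}\,\Theta .$$
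Since $d(gZ)=\det(CZ+D)^{-3}dZ$, equation (2) gives $\Theta|g=\Theta_{v_0g}$.

The form $\Theta$ is polynomial on the space of all complex symmetric matrices. We can therefore integrate it along the segment from $\bar Z$ to $Z$. With $h(t,Z)=\operatorname{Re}Z+it\operatorname{Im}Z$, define
$$\eta_0=\int_{-1}^1\iota_{\partial_t}(h^*\Theta)\,dt .$$
This is a purely imaginary 2-form, and the homotopy formula gives $d\eta_0=\Theta-\bar\Theta$.

An element $g$ with $C=0$ acts on $Z$ by a real affine map, so it commutes with $h$. For such $g$ we have $\eta_0|g=\det(D)^{-n}\eta_0$ and $v_0g=\det(D)v_0$. Hence, for every real Lagrangian bivector $v=v_0g$, the form $\eta_v=\eta_0|g$ is well defined. It satisfies
$$d\eta_v=\Theta_v-\bar\Theta_v,\qquad \eta_v|g=\eta_{vg},\qquad \eta_{cv}=c^{-n}\eta_v. \tag{3}$$

Fix an invariant metric on the bundle of $\mathcal P_j$-valued forms. The subgroup $C=0$ is transitive on $\mathfrak H_2$, so $|\eta_0|$ is a constant multiple of $(\det\operatorname{Im}Z)^{n/2}$. Therefore
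$$|\eta_v|=\mathrm{const}\cdot(\det\operatorname{Im}Z)^{n/2}\,|z_Z(v)|^{-n}. \tag{4}$$
The same argument applies to all derivatives with respect to an invariant connection.

For a self-dual lattice $\Lambda\subset\mathbb Q^4$, put
$$\omega_\Lambda=\sum_v\Theta_v,\qquad \eta_\Lambda=\sum_v\eta_v,$$
where $v$ runs through the primitive Lagrangian bivectors in $\bigwedge^2\Lambda$, up to sign. Since $n>3$, the Siegel Eisenstein series converges absolutely. By (4), both sums converge locally uniformly with all their derivatives. We have
$$d\eta_\Lambda=\omega_\Lambda-\bar\omega_\Lambda,\qquad \eta_\Lambda|g=\eta_{\Lambda g}\quad(g\in \mathrm{Sp}_4(\mathbb Q)).$$

For $\Lambda_0=\mathbb Z^4$ we write simply $\omega$ and $\eta$. Thus $\omega=\mathrm{Eis}_n(Z)\,\Theta$, where $\mathrm{Eis}_n$ is the level-one Siegel Eisenstein series of weight $n$, with constant term 1.

## 3. The Eisenstein class is a Hodge class

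Let $\mathcal A_2$ be the moduli stack over $\mathbb Q$ of principally polarized abelian surfaces. Let $\mathcal W$ be the $j$-th fibre power of the universal surface. It has dimension $d$.

We have $\mathcal W=[W/G]$, where $W$ is the smooth variety obtained by adding a level-3 structure and $G=\mathrm{GSp}_4(\mathbb F_3)$. The motive and the cohomology groups of $\mathcal W$ are defined as the $G$-invariants of those of $W$. Given a principally polarized abelian surface $B$ over a smooth base, we can pull classes on $\mathcal W$ back to $B^j$: pull back over the $G$-torsor of level-3 structures, then descend.

Analytically, $\mathcal W$ is the quotient of $\mathfrak H_2\times(\mathbb R^4/\Lambda_0)^j$ by $\mathrm{Sp}_4(\mathbb Z)$, with complex coordinates $aZ+b$ on each torus. Multiplication by integers on the fibres splits the Leray spectral sequence, so
$$H^m(\mathcal W)=\bigoplus_{p+q=m}H^p\Big(\mathcal A_2,\ \bigwedge\nolimits^q\big((\mathbb Q^4)^{\oplus j}\big)^\vee\Big). \tag{5}$$
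The summands are represented by forms that are constant along the fibres.

By polarization and the projection $\bigwedge^2\mathbb Q^4\to V$, an element of $\mathcal P_j$ gives a constant $2j$-form on $(\mathbb R^4)^j$. We use this to regard $\omega$ and $\eta$ as forms on $\mathcal W$, of degrees $d$ and $d-1$. Then $\Theta$ becomes the wedge of the differentials of all the complex coordinates.

Let $V_{i,i}$ be the representation of $\mathrm{Sp}_4$ of highest weight $(i,i)$. Then $\mathcal P_j=V_{j,j}\oplus V_{j-2,j-2}\oplus\dots\oplus V_{1,1}$. Since $z_Z$ is isotropic, $\omega$ takes values in $V_{j,j}$.

We use the following known facts.

**(F1)** The logarithmic $d$-forms on $\mathcal W$ are the forms $\Phi(Z)\Theta$, with $\Phi$ a level-one Siegel modular form of weight $n$. The form $(2\pi i)^d\Phi\Theta$ is defined over $\mathbb Q$ if $\Phi$ has rational Fourier coefficients [FC, Ch. V–VI]. The series $\mathrm{Eis}_n$ has rational coefficients (Siegel). For $n=4,6,8$ it spans the space of forms of weight $n$ (Igusa).

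**(F2)** For odd $i$ we have $H^2(\mathcal A_2,V_{i,i})=0$. For $n=4,6,8$, the space $H^3(\mathcal A_2,V_{j,j})$ is one-dimensional. Both statements are Poincaré dual to cases of [Pe, Theorem 2.1].

**(F3)** For any even $n\ge4$, the quotient of $H^3(\mathcal A_2,V_{j,j})$ by its inner cohomology consists of one line and of the classes induced from level-one elliptic cusp forms of weights $n$ and $2n-2$ [Ha; compare Pe, Theorem 2.1]. For a cusp eigenform with $p$-th coefficient $b_p$, the corresponding eigenvalue of $T(p)$ is $(1+p^{n-2})b_p$ in the first case and $b_p+p^{n-2}+p^{n-1}$ in the second.

Fact (F3) is not needed for Theorem 1.

**Proposition 4.** The class $[\omega]$ is a nonzero element of $H^d(\mathcal W,\mathbb Q)$. It spans a Hodge substructure isomorphic to $\mathbb Q(-d)$. This line is a generalized eigenspace of $T(p)$ on $H^3(\mathcal A_2,V_{j,j})$.

*Proof.* Consider the real $d$-torus on which $\operatorname{Im}Z$ is fixed, all coordinates $a$ vanish, and $\operatorname{Re}Z$ and all coordinates $b$ vary modulo 1. The integral of $\omega$ over this torus is, up to sign, the constant term of $\mathrm{Eis}_n$, which is 1. Thus $[\omega]\ne0$, and $[\omega]$ is rational as soon as the line it spans is rational. By (F1), $[\omega]\in F^d$. For $n\le8$, (F2) now finishes the proof.

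In general, $T(p)$ acts on $\omega$ by the rational number $\lambda=(1+p^{n-2})(1+p^{n-1})$. It suffices to show that $\lambda$ has algebraic multiplicity one.

On differential forms, $T(p)$ is $p^{n-3}$ times a sum of $1+p+p^2+p^3$ local isometries. Inner cohomology is a Hecke subquotient of the space of $L^2$ harmonic forms. Its eigenvalues therefore have absolute value at most
$$p^{n-3}(1+p+p^2+p^3)=\lambda-(p^{n-3}-1)(p^n-1)<\lambda .$$
The eigenvalues listed in (F3) also differ from $\lambda$, because a cusp eigenform of weight $k$ has $|b_p|<1+p^{k-1}$. Only one dimension remains. ∎

## 4. The Eisenstein class is motivic for n ≤ 8

Consider the following statement, which is an instance of the Beilinson–Hodge conjecture.

**(BH$_n$)** There is a class $\xi\in H^d_{\mathcal M}(\mathcal W,\mathbb Q(d))$ with de Rham realization $(2\pi i)^d\omega$.

Sections 5–7 show that (BH$_n$) implies the conclusion of Theorem 1 for $r=n-1$ and all $f$. In this section we prove (BH$_n$) for $n=4,6,8$.

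**Proposition 5.** If $j\le5$, the motive of $\mathcal W$ becomes mixed Tate over a number field.

*Proof.* We first work over $\mathbb C$. With rational coefficients, the Chow groups and the compactly supported motive of a finite quotient stack agree with those of its coarse space. Call such a stack *small* if its Chow groups are finite-dimensional, and *Tate* if its compactly supported motive is mixed Tate.

The localization sequences and homotopy invariance give the following rules.

* Smallness passes to open subsets, proper images and finite unions of strata.
* If two of a space, a closed subspace and its complement are Tate, then so is the third.
* Both properties pass to finite quotients and to torsors under split tori. For the latter, note that a $\mathbb G_m$-torsor is a line bundle minus its zero section.

We also use the theorem of Jannsen and Kimura [Ki]: a Chow motive over $\mathbb C$ with finite-dimensional Chow groups is a sum of powers of the Lefschetz motive. In particular, a small finite quotient of a smooth projective variety is Tate, and a product of two such quotients is small.

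*Step 1: genus one.* For $m\le10$, the stack $\overline{\mathcal M}_{1,m}$ is small [Bel; CL2, §5]. Its coarse space is a finite quotient of a smooth projective variety, so it is Tate. Induction over the boundary strata shows that $\mathcal M_{1,m}$ is Tate as well.

Let $\mathcal E^k$ be the $k$-th fibre power of the universal elliptic curve over $\mathcal M_{1,1}$. It is stratified by copies of $\mathcal M_{1,m}$ with $m\le k+1$. Hence, for $k\le9$, the stack $\mathcal E^k$ is small and Tate, and $\mathcal E^k\times\mathcal E^k$ is small.

*Step 2: $\mathcal W$ is small.* The part of $\mathcal W$ lying over products of elliptic curves is a proper image of $\mathcal E^j\times\mathcal E^j$.

The rest lies over $\mathcal M_2$. It is a proper image of the $2j$-th fibre power of the universal genus-two curve, through the map $(P,Q)\mapsto P+Q-K_C$ on each pair of factors. That fibre power is stratified by copies of $\mathcal M_{2,m}$ with $m\le2j\le10$. For these $m$, the Chow ring of $\mathcal M_{2,m}$ is generated by the $\psi$-classes [CL1, Theorem 1.1], and so is finite-dimensional.

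*Step 3: the boundary.* Choose a smooth projective toroidal compactification $\overline W$ of $W$, using a cone decomposition invariant under the full level-one group. Then $G$ acts on $\overline W$. Put $\overline{\mathcal W}=[\overline W/G]$.

By the description of toroidal boundary strata [FC, Ch. VI; Pi], each boundary stratum of $\overline{\mathcal W}$ is a finite quotient of one of two kinds of space.

* Over the zero-dimensional cusp, it is a quotient of a torus.
* Over the one-dimensional cusp, it is a quotient of a split torus torsor over $\mathcal E^{j+1}$. One elliptic factor records the extension class of the semi-abelian surface, and the others record the images of the $j$ points.

By Step 1, the boundary is small and Tate.

Steps 2 and 3 show that $\overline{\mathcal W}$ is small. It is therefore Tate. Removing the boundary shows that $\mathcal W$ is Tate. By duality, the motive $M(\mathcal W_{\mathbb C})$ is mixed Tate.

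Finitely many morphisms and triangles exhibit this last fact. By continuity of $DM$, they are defined over a finitely generated $\mathbb Q$-subalgebra of $\mathbb C$. Specializing at a closed point gives the result over a number field. ∎

**Proposition 6.** (BH$_n$) holds for $n=4,6,8$.

*Proof.* Let $k\subset\mathbb C$ be a Galois number field over which $M(\mathcal W)$ is mixed Tate. The triangulated category of mixed Tate motives over $k$ has a $t$-structure whose heart $MT(k)$ has cohomological dimension one (Levine; see [DG, §1]).

Put $P=H^d(\mathcal W_k)(d)\in MT(k)$. The map
$$H^d_{\mathcal M}(\mathcal W_k,\mathbb Q(d))\to\operatorname{Hom}_{MT(k)}(\mathbb Q(0),P)$$
is then surjective.

The weights of $P$ are at most 0. Its weight-zero quotient has dimension at most $\dim F^dH^d(\mathcal W)$, which is 1 by (F1). By Proposition 4, this quotient is $\mathbb Q(0)$, and the map $P\to\mathbb Q(0)$ splits in the Hodge realization. Since $\mathcal W$ is defined over $\mathbb Q$, this holds at every embedding of $k$.

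We lift the splitting along the weight filtration $W_\bullet P$. Suppose that $P/W_{-2m}P\to\mathbb Q(0)$ has a section, as it does for $m=1$. The obstruction to lifting it to $P/W_{-2m-2}P$ lies in a sum of copies of
$$\operatorname{Ext}^1_{MT(k)}(\mathbb Q(0),\mathbb Q(m))=K_{2m-1}(k)_{\mathbb Q}.$$
In each Hodge realization the section is unique, for weight reasons, and so it does lift there. Thus the obstruction has trivial Hodge realization at every embedding. It vanishes by Borel's theorem if $m\ge2$, and by the injectivity of $k^\times\otimes\mathbb Q\to\mathbb C^\times\otimes\mathbb Q$ if $m=1$.

We obtain a class over $k$ with realization $(2\pi i)^d\omega$. This form is defined over $\mathbb Q$ by (F1). The average of the class over $\operatorname{Gal}(k/\mathbb Q)$ therefore has the same de Rham realization, and it descends to $\mathbb Q$. ∎

## 5. Classes on Y × Y

In §§5–7 we assume (BH$_n$) and fix the class $\xi$.

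### A combination of lattices

Decompose $\mathbb Q^4=\mathbb Q^2\oplus\mathbb Q^2$ by the coordinates $(a_1,b_1)$ and $(a_2,b_2)$. The graph of a matrix $\gamma\in\mathrm{GL}_2$ is Lagrangian exactly when $\det\gamma=-1$. In that case put
$$v_\gamma=(e_1,e_1\gamma)\wedge(e_2,e_2\gamma).$$

Let $U_1(N)\subset\mathrm{GL}_2(\hat{\mathbb Z})$ be the group of matrices with bottom row congruent to $(0,1)$ modulo $N$. Define
$$\mathcal K=\{(k_1,k_2)\in U_1(N)^2:\det k_1=\det k_2\}\subset\mathrm{GSp}_4(\hat{\mathbb Z}),$$
$$\mathcal G=\{\gamma\in\mathrm{GL}_2(\mathbb Q):\det\gamma=-1,\ \gamma\in U_1(N)_p\text{ for all }p\mid N\}.$$
The group $\mathcal K$ acts on self-dual lattices with finite orbits. For a rational matrix $\gamma$, let $\nu(\gamma)$ be the least positive integer such that $\nu(\gamma)\gamma$ is integral.

**Lemma 7.** There is a finitely supported, $\mathcal K$-invariant function $\Lambda\mapsto c_\Lambda\in\mathbb Q$ on self-dual lattices such that
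$$\sum_\Lambda c_\Lambda\,\eta_\Lambda=\sum_{\gamma\in\mathcal G}\nu(\gamma)^{-n}\,\eta_{v_\gamma}.$$

*Proof.* Let $I_p$ be the space of locally constant, $\mathbb Q$-valued functions $\varphi$ on Lagrangian bivectors over $\mathbb Q_p$ satisfying $\varphi(cv)=|c|_p^{-n}\varphi(v)$. Each self-dual lattice gives an element $\varphi_{\Lambda,p}(v)=\|v\|_{\Lambda,p}^{-n}$ of $I_p$, where the norm is defined by $\bigwedge^2\Lambda\otimes\mathbb Z_p$. By (3),
$$\eta_\Lambda=\sum_{\Pi}\Big(\prod_p\varphi_{\Lambda,p}(v_\Pi)\Big)\eta_{v_\Pi},$$
where $\Pi$ runs over the rational Lagrangian planes and $v_\Pi$ is any generator of $\bigwedge^2\Pi$.

The space $I_p\otimes\mathbb C$ is the Siegel degenerate principal series of $\mathrm{Sp}_4(\mathbb Q_p)$, with trivial character and normalized parameter $n-\frac32$. This series is irreducible when the parameter exceeds $\frac32$ (Gustafson; see [KR]). The functions $\varphi_{\Lambda,p}$ are the translates of its spherical vector, so they span $I_p$.

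For $p\mid N$, define $\varphi_p\in I_p$ by $\varphi_p(cv_\gamma)=|c|_p^{-n}$ when $\gamma\in U_1(N)_p$, and by zero on all other Lagrangian bivectors. For $p\nmid N$, put $\varphi_p=\varphi_{\Lambda_0,p}$. Then $\prod_p\varphi_p$ is a finite rational combination $\sum_\Lambda c_\Lambda\prod_p\varphi_{\Lambda,p}$. It is $\mathcal K$-invariant, so by averaging we can make the coefficients invariant.

Since $N>1$, this function vanishes on all Lagrangian planes except the graphs of elements of $\mathcal G$. The Plücker coordinates of $v_\gamma$ are, up to sign, 1 and the entries of $\gamma$. Hence the value at $v_\gamma$ is $\nu(\gamma)^{-n}$. ∎

### The motivic classes

Choose a multiple $m$ of $N$ such that $m\Lambda_0\subset\Lambda\subset m^{-1}\Lambda_0$ whenever $c_\Lambda\ne0$. Let $S/\mathbb Q$ be the surface classifying pairs of elliptic curves $(E_1,E_2)$ with full level-$m^2$ structures having the same Weil pairing. The map $S\to Y\times Y$ is a finite étale Galois cover, whose group is a quotient of $\mathcal K$. Let $S^0=(\Gamma(m^2)\backslash\mathfrak H)^2$ be the standard component of $S(\mathbb C)$.

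The level structures identify $(E_1\times E_2)[m^2]$ with $m^{-2}\Lambda_0/\Lambda_0$. The subgroup $m^{-1}\Lambda/\Lambda_0$ is maximal isotropic. Dividing by it gives an isogeny
$$\psi:E_1\times E_2\to B_\Lambda$$
onto a principally polarized abelian surface over $S$. Over $S^0$, we have $B_\Lambda\cong\mathbb R^4/\Lambda$, with the complex structure given by $Z=\operatorname{diag}(\tau_1,\tau_2)$. In these terms $\psi$ is multiplication by $m$.

Let $\theta$ be the class of the divisor $(0\times E_2)-(E_1\times0)$. Let $\theta_1,\dots,\theta_j$ be its pullbacks to the fibre power $\varpi:(E_1\times E_2)^j\to S$. For a class $x$ on $B_\Lambda^j$, put
$$Q_\Lambda(x)=m^{-2j}\,\varpi_*(\psi^*x\cup\theta_1\cup\dots\cup\theta_j).$$
This operation lowers the degree by $2j$ and the twist by $j$. Applying it to the pullback of $\xi$ gives a class
$$\Xi_\Lambda\in H^3_{\mathcal M}(S,\mathbb Q(n)).$$

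Changing the level structures by an element of $\mathcal K$ permutes the pairs $(B_\Lambda,\psi)$ according to the action on lattices. Hence $\sum c_\Lambda\Xi_\Lambda$ is $\mathcal K$-invariant. It descends to a class over $\mathbb Q$,
$$\Xi\in H^3_{\mathcal M}(Y\times Y,\mathbb Q(n)).$$

Put $\varepsilon=\partial_{a_2}\wedge\partial_{b_2}-\partial_{a_1}\wedge\partial_{b_1}\in V$, where the $\partial$'s denote the basis vectors. It is fixed by $\mathrm{SL}_2\times\mathrm{SL}_2$, and $z_Z(\varepsilon)=2u$. For a real matrix $\gamma$ of determinant $-1$, define a 2-form on $\mathfrak H\times\mathfrak H$ by
$$\kappa_\gamma=\eta_{v_\gamma}(\varepsilon)\big|_{u=0}.$$

**Lemma 8.**

(a) In Betti cohomology, $Q_\Lambda$ kills the pullback of $H^{d-1}(\mathcal W)$.

(b) We have $\operatorname{reg}\Xi=\pm\frac12(2\pi i)^n[\kappa]$, where $\kappa=\sum_{\gamma\in\mathcal G}\nu(\gamma)^{-n}\kappa_\gamma$.

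*Proof.* The Betti class of the zero section of $E_i$ is represented by the constant form $\pm2\pi i\,da_i\wedge db_i$. Its other Leray components vanish, because the class is invariant under $-1$ and the base curve is affine. Thus $\theta$ is represented by $\pm2\pi i\,(da_1\wedge db_1-da_2\wedge db_2)$.

For a constant 2-form $\phi$ on $\mathbb R^4$,
$$\int_{\mathbb R^4/\Lambda_0}\phi\wedge(da_1\wedge db_1-da_2\wedge db_2)=\phi(\varepsilon).$$
Consider forms over $S^0$ that are constant along the fibres. By this formula, $Q_\Lambda$ kills every fibre degree except $2j$. In fibre degree $2j$ it is $\pm(2\pi i)^{-j}$ times evaluation at $\varepsilon^{\otimes j}$, with a sign independent of $\Lambda$.

Evaluation at $w^{\otimes j}$, for $w\in V$, defines an $\mathrm{Sp}_4$-equivariant map from constant $2j$-forms to $\mathcal P_j$. By (5), the map in (a) therefore factors through $H^2(\mathcal A_2,\mathcal P_j)$, which is zero by (F2). The other components of $S(\mathbb C)$ are obtained from $S^0$ by changing the level structures, which only changes $\Lambda$. This proves (a).

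By (R1) and the identity $d\eta=\omega-\bar\omega$, the regulator of $\xi$ is represented by
$$\Big((2\pi i)^d\omega,\ \tfrac12(2\pi i)^d\eta+\eta'\Big)$$
for some closed form $\eta'$ on $\mathcal W$. Write $\Lambda=\Lambda_0g$ with $g\in\mathrm{Sp}_4(\mathbb Q)$. The pullback of $\eta$ to $B_\Lambda^j$ over $S^0$ is $\eta|g=\eta_\Lambda$. Since $\dim B_\Lambda^j=d-1$, (R2) and (a) give
$$\operatorname{reg}\Xi_\Lambda|_{S^0}=\pm\tfrac12(2\pi i)^n\big[\eta_\Lambda(\varepsilon)|_{u=0}\big].$$
Now sum over $\Lambda$ using Lemma 7. Pullback from $Y(\mathbb C)^2$ to $S^0$ is injective on cohomology, so (b) follows. ∎

## 6. The regulator

For $\det\gamma=-1$, let $\sigma_\gamma(\tau)=\gamma^{-1}\bar\tau$. This is an antiholomorphic isometry of $\mathfrak H$. The next lemma says that $\kappa_\gamma$ is a nonzero multiple of a Thom form for its graph.

**Lemma 9.** The form $\kappa_\gamma$ is closed. If $\rho$ is the hyperbolic distance from $\tau_2$ to $\sigma_\gamma(\tau_1)$, then $|\kappa_\gamma|=O(e^{-n\rho/2})$. For all $\gamma$ and $\tau_1$,
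$$\int_{\{\tau_1\}\times\mathfrak H}\kappa_\gamma=I:=-\frac{\pi i}{2^{j+2}(j+1)}\int_{-1}^1(1-t^2)^{j+1}\,dt\ \in\ \pi i\,\mathbb Q^\times .$$

*Proof.* Forms of type $(3,0)$ and $(0,3)$ vanish on a complex surface, so $\kappa_\gamma$ is closed by (3). Also by (3), for $h_1,h_2\in\mathrm{SL}_2(\mathbb R)$,
$$(h_1,h_2)^*\kappa_\gamma=\kappa_{h_1^{-1}\gamma h_2}. \tag{6}$$
We may therefore assume that $\gamma=\operatorname{diag}(1,-1)$, and compute the integral at $\tau_1=i$.

We have $v_\gamma=-v_0g$ for the symplectic matrix
$$g=\begin{pmatrix}0&0&-\frac12&-\frac12\\-\frac12&\frac12&0&0\\1&1&0&0\\0&0&-1&1\end{pmatrix}.$$
Its automorphy factor is $J=\tau_1+\tau_2+2u$. On $u=0$ the vector $\varepsilon$ has constant norm, and
$$\frac{|\tau_1+\tau_2|^2}{4\operatorname{Im}\tau_1\operatorname{Im}\tau_2}=\cosh^2(\rho/2).$$
The bound on $|\kappa_\gamma|$ now follows from (4).

A direct calculation gives
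$$Z':=gZ=\frac1J\begin{pmatrix}-1&\frac{\tau_2-\tau_1}2\\ \frac{\tau_2-\tau_1}2&\tau_1\tau_2-u^2\end{pmatrix},\qquad \det Z'=\frac uJ-\frac14 .$$
By (2), $z_{Z'}(\varepsilon g^{-1})=2u/J=2\det Z'+\frac12$. This is a polynomial identity in $Z'$, so it holds for all complex symmetric $Z'$. Hence $\kappa_\gamma$ is obtained by integrating
$$\big(2\det Z'+\tfrac12\big)^j\,dZ'$$
along the segments $Z'_t=h(t,Z')$.

Now set $\tau_1=i$ and $u=0$, and use the disc coordinate $\zeta=x+iy=(\tau_2-i)/(\tau_2+i)$. Then
$$Z'=\frac12\begin{pmatrix}i(1-\zeta)&\zeta\\ \zeta&i(1+\zeta)\end{pmatrix},\qquad Z'_t=\frac12\begin{pmatrix}it+(y-itx)&x+ity\\x+ity&it-(y-itx)\end{pmatrix}.$$
It follows that
$$2\det Z'_t+\tfrac12=\tfrac12(1-t^2)(1-|\zeta|^2),\qquad dZ'_t=-\tfrac i4(1-t^2)\,dt\wedge dx\wedge dy .$$
Since $\int_{|\zeta|<1}(1-|\zeta|^2)^j\,dx\,dy=\pi/(j+1)$, the integral equals $I$. ∎

Let $\Gamma=\Gamma_1(N)$, which acts freely on $\mathfrak H$. Let $\Delta$ be the group of $\delta\in\mathrm{SL}_2(\mathbb Q)$ that lie in $U_1(N)_p$ for all $p\mid N$. For $\ell$ prime to $N$, define the Hecke operator
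$$R_\ell=\sum_{\delta\in\Gamma\backslash\Delta,\ \nu(\delta)=\ell}\delta^* .$$

**Proposition 10.** For closed, compactly supported 1-forms $\alpha,\beta$ on $Y(\mathbb C)$,
$$\int_{Y\times Y}\kappa\wedge p_1^*\alpha\wedge p_2^*\beta=I\sum_{(\ell,N)=1}\ell^{-n}\int_Y\alpha\wedge F_\infty R_\ell\,\beta .$$

*Proof.* The series defining $\kappa$ converges absolutely and locally uniformly, so we may unfold it using (6). The double coset $\Gamma\gamma\Gamma\subset\mathcal G$ contributes $\nu(\gamma)^{-n}$ times
$$\int_{\Gamma_\gamma\backslash(\mathfrak H\times\mathfrak H)}\kappa_\gamma\wedge p_1^*\alpha\wedge p_2^*\beta, \tag{7}$$
where $\Gamma_\gamma=\Gamma\cap\gamma\Gamma\gamma^{-1}$ acts by $(h,\gamma^{-1}h\gamma)$.

The function $b(\tau_1,\tau_2)=\int_{\sigma_\gamma(\tau_1)}^{\tau_2}\beta$ is $\Gamma_\gamma$-invariant. It satisfies
$$db=p_2^*\beta-p_1^*\sigma_\gamma^*\beta,\qquad |b|=O(\rho).$$

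Apply Stokes' theorem to $b\,\kappa_\gamma\wedge p_1^*\alpha$ on the region $\rho\le R$. The support of $\alpha$ in $\Gamma_\gamma\backslash\mathfrak H$ is compact, so the relevant part of the boundary has volume $O(e^R)$. By Lemma 9, the boundary term is $O(R\,e^{R-nR/2})$, which tends to zero.

We may therefore replace $p_2^*\beta$ by $p_1^*\sigma_\gamma^*\beta$ in (7). Integrating over $\tau_2$ shows that (7) equals $I\int_{\Gamma_\gamma\backslash\mathfrak H}\alpha\wedge\sigma_\gamma^*\beta$. The total is
$$I\sum_{\gamma\in\mathcal G/\Gamma}\nu(\gamma)^{-n}\int_Y\alpha\wedge\sigma_\gamma^*\beta,$$
with the terms grouped by double cosets.

Finally, write $\gamma^{-1}=\delta\operatorname{diag}(-1,1)$. Then $\delta$ runs over $\Gamma\backslash\Delta$, we have $\nu(\delta)=\nu(\gamma)$, and $\sigma_\gamma(\tau)=\delta(-\bar\tau)$. Complex conjugation on $Y(\mathbb C)$ is induced by $\tau\mapsto-\bar\tau$, so $\sigma_\gamma^*=F_\infty\delta^*$. ∎

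A superscript $N$ on an Euler product indicates that the factors at primes dividing $N$ are omitted.

**Lemma 11.** On $M_{f,B}\otimes\mathbb R$, the operator $\sum_\ell\ell^{-n}R_\ell$ is multiplication by
$$D_f=\frac{L^N(\mathrm{Ad}f,n-1)}{\zeta^N(n)\,\zeta^N(2n-2)}\ \in\ K^\times\cdot(2\pi i)^{2-3n}L(\mathrm{Ad}f,n-1).$$

*Proof.* The operator $\sum_{\ell'\mid\ell}R_{\ell'}$ is the sum over $\Gamma$-cosets of integer matrices of determinant $\ell^2$ that are congruent to $\left(\begin{smallmatrix}\ell&*\\0&\ell\end{smallmatrix}\right)$ modulo $N$. It thus equals $\langle\ell\rangle^{-1}T(\ell^2)$, which acts on $M_f$ as $\chi(\ell)^{-1}a_{\ell^2}$. Hence, on $M_f$,
$$\zeta^N(n)\sum_\ell\ell^{-n}R_\ell=\sum_{(\ell,N)=1}\chi(\ell)^{-1}a_{\ell^2}\,\ell^{-n}.$$

Let $\alpha_p,\beta_p$ be the roots of $x^2-a_px+\chi(p)p$. The Euler factor of the right side at $p\nmid N$ is
$$\frac{1+p^{1-n}}{\big(1-\frac{\alpha_p}{\beta_p}p^{1-n}\big)\big(1-\frac{\beta_p}{\alpha_p}p^{1-n}\big)}=(1-p^{2-2n})\,L_p(\mathrm{Ad}f,n-1).$$
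This gives the formula for $D_f$.

Since $n$ is even, $\zeta(n)\zeta(2n-2)\in\mathbb Q^\times(2\pi i)^{3n-2}$. The omitted Euler factors take values in $K^\times$ at these points. ∎

## 7. Proof of Theorem 1

Let $n\in\{4,6,8\}$. By Proposition 6, (BH$_n$) holds, so the class $\Xi$ is defined.

**Passing to $X\times X$.** Let $C=X\setminus Y$. Define the Chow–Künneth decomposition of $X$ using a rational divisor $o$ of degree one supported on $C$. There is a Gysin triangle
$$M(Y)\to M(X)\to M(C)(1)[2].$$
The restriction of the second map to the summand $M_1(X)$ is given by the divisor classes $c-o$, for the cusps $c$. These are torsion by the Manin–Drinfeld theorem. So the inclusion of $M_1(X)$ lifts to a morphism $\mu:M_1(X)\to M(Y)$.

Put $\Xi_X=(\mu\otimes\mu)^*\Xi$. It lies in the $h^1\otimes h^1$ summand of $H^3_{\mathcal M}(X\times X,\mathbb Q(n))$.

**The regulator.** In Betti cohomology, $\mu^*$ is a retraction of $H^1(X)\to H^1(Y)$. Its transpose is a section of $H^1_c(Y)\to H^1(X)$. Lemma 8 and Proposition 10 therefore give, for $\alpha,\beta\in H^1(X(\mathbb C),\mathbb R)$,
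$$\int_{X\times X}\operatorname{reg}\Xi_X\wedge p_1^*\alpha\wedge p_2^*\beta=\pm\tfrac12(2\pi i)^nI\int_X\alpha\wedge F_\infty\sum_\ell\ell^{-n}R_\ell\,\beta .$$

Poincaré duality, with pairing $(2\pi i)^{-1}\int_X$, identifies $(h^1\otimes h^1)(n)$ with $\underline{\operatorname{End}}(h^1)(r)$. Under this identification,
$$\operatorname{reg}\Xi_X=\pm\tfrac12(2\pi i)^{n-1}I\cdot F_\infty\sum_\ell\ell^{-n}R_\ell .$$

By Lemma 11, the restriction of this operator to $M_{f,B}$ is $\pm\frac12(2\pi i)^{n-1}I\,D_f\,F_\infty$. It is $K$-linear and has trace zero. It is therefore the regulator of the projection of $\Xi_X$ to the direct summand $\mathrm{Ad}_f(r)$.

By Lemmas 9 and 11, the scalar $\frac12(2\pi i)^{n-1}I\,D_f$ lies in
$$K^\times\cdot(2\pi i)^{(n-1)+1+(2-3n)}L(\mathrm{Ad}f,r)=K^\times\cdot(2\pi i)^{-2r}L(\mathrm{Ad}f,r).$$
Rescaling by an element of $K^\times$ gives a class $\xi_f$ satisfying (1).

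**Integrality.** Integrality in Scholl's sense [Sc] can be checked over a finite extension of $\mathbb Q$. Choose one over which $X$ has a regular, split semistable model. Blowing up the pairs of nodes in the square of this model gives a regular model of $X\times X$. Each closed fibre is a union of open subsets of products of two smooth projective curves, together with curves and points.

Over a finite field, the higher $K$-groups of points, of smooth projective curves and of products of two such curves are torsion. These are results of Quillen, Harder and Kahn [Ka]; the last uses Tate's theorem. By localization, $K'_i\otimes\mathbb Q$ of every closed fibre vanishes for $i\ge3$.

The obstruction to integrality of a class in $K_{2n-3}(X\times X)$ lies in the groups $K'_{2n-4}$ of the closed fibres. Since $2n-4\ge4$, it vanishes. ∎

## 8. Proof of Theorem 3

Now let $n\ge4$ be any even integer. We use the realization of $DM(\mathbb Q)$ in the derived category of Nori motives, which is compatible with Hodge realizations [HM, Tu].

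**The Eisenstein line.** The summand $H^3(\mathcal A_2,V_{j,j})$ of $H^d(\mathcal W)$ is cut out by algebraic correspondences [An], and $T(p)$ is algebraic. By Proposition 4, the line spanned by $[\omega]$ is therefore a Nori submotive $\mathcal L\subset H^d(\mathcal W)$.

This submotive has weight $2d$. Iterated residues at the zero-dimensional strata of a normal crossings compactification embed $\mathcal L(d)$ in an Artin motive. Hence $\mathcal L(d)$ is the motive of a character of order at most two. Its generator $(2\pi i)^d\omega$ is rational in both the Betti and the de Rham realizations, by Proposition 4 and (F1). A nontrivial quadratic character has an irrational period, so $\mathcal L(d)=\mathbb Q(0)$.

**The extension.** For each $\Lambda$ in Lemma 7, the pullback map $R\Gamma(\mathcal W)\to R\Gamma(B_\Lambda^j)$ gives an exact sequence of Nori motives
$$H^{d-1}(\mathcal W)\to H^{d-1}(B_\Lambda^j)\to H^d(\mathcal W,B_\Lambda^j)\to H^d(\mathcal W)\to H^d(B_\Lambda^j).$$
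Since $\dim B_\Lambda^j=d-1$, the form $\omega$ pulls back to zero. So $\mathcal L$ lies in the kernel of the last map.

Pull the sequence back to $\mathcal L$ and twist by $d$. Then push out by $Q_\Lambda$, which is possible by Lemma 8(a); the proof of that part did not use (BH$_n$). This gives a class
$$\Xi_\Lambda\in\operatorname{Ext}^1\big(\mathbb Q(0),H^2(S)(n)\big).$$

**Its real Hodge class.** In the relative de Rham complex, the pair $(\omega,0)$ is a lift of $[\omega]$ lying in $F^d$, and $(\operatorname{Re}\omega,0)$ is a real lift. Their difference is $(\frac12d\eta,0)$, which is cohomologous to $(0,\pm\frac12\eta|_{B^j_\Lambda})$. So the real Hodge class of $\Xi_\Lambda$ on $S^0$ is
$$\pm\tfrac12(2\pi i)^n\big[\eta_\Lambda(\varepsilon)|_{u=0}\big],$$
exactly as in the proof of Lemma 8(b).

The sum $\sum c_\Lambda\Xi_\Lambda$ is $\mathcal K$-invariant. It thus defines an extension of $\mathbb Q(0)$ by $H^2(Y\times Y)(n)$, with real class $\pm\frac12(2\pi i)^n[\kappa]$. The map $(\mu\otimes\mu)^*$, the projection to $\mathrm{Ad}_f(r)$ and multiplication by elements of $K^\times$ are all morphisms of Nori motives. Applying them as in §7 gives an extension whose real Hodge class is the right side of (1). ∎
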